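# Sheaves on the loop space of the nilpotent cone and 3d mirror symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the category of loop group equivariant sheaves on a loop Lie algebra that are supported on the nilpotent loops. For $GL_n$ it is the derived category of $\mathrm{Hilb}^n(\mathbb C^\times\times\mathbb C)$, suitably regraded and completed. The equivalence extends to a functor on all equivariant sheaves of bounded depth, which recovers the affine Springer fiber–sheaf correspondence of Gorsky, Kivinen and Oblomkov. For simply connected groups we obtain a generalized Springer correspondence, and for the ADHM representation we obtain $\mathrm{Hilb}^n(\mathbb C^2)$. The main step is a categorical form of the homogeneity theorem of Waldspurger and DeBacker.

## 1. Introduction

Let $G$ be a connected complex reductive group with Lie algebra $\mathfrak g$, maximal torus $T$ and Weyl group $W$. Put $\widetilde W=X_*(T)\rtimes W$, $\mathcal O=\mathbb C[[t]]$ and $\mathcal K=\mathbb C((t))$. Sheaves have coefficients in $\overline{\mathbb Q}_\ell$, which we identify with $\mathbb C$.

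Gorsky, Kivinen and Oblomkov [GKO] assemble the homology of the affine Springer fibers $\mathrm{Sp}_{t^k\gamma}$, $k\ge0$, into a sheaf $\mathcal F_\gamma$ on a partial resolution of $T^*T^\vee/W$. They view $\gamma\mapsto\mathcal F_\gamma$ as the effect, on certain objects, of an equivalence of categories predicted by physics. They leave open both the equivalence and the functoriality of their construction. In this paper we construct the functor and prove an equivalence.

### 1.1. Main results

Let $N$ be a representation of $G$ with null cone $\mathcal N$, and let $p_i$ be homogeneous generators of $\mathbb C[N]^G$ of positive degree. The *depth* of $v\in N(\mathcal K)$ is $\min_i \mathrm{val}(p_i(v))/\deg p_i$.

Let $\mathcal D$ be the derived category of all sheaves on $N(\mathcal K)/G(\mathcal K)$. For $r\in\mathbb R$, let $\mathcal D^{>r}$ consist of the sheaves that vanish on the open locus of depth $\le r$. We set
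$$\mathcal D^{\rm bd}=\bigcup_r\mathcal D^{>r},\qquad \mathcal D_{\rm nil}=\bigcap_r\mathcal D^{>r}.$$
Thus $\mathcal D_{\rm nil}$ consists of all equivariant sheaves that vanish away from $\mathcal N(\mathcal K)$. They are the analogues of invariant distributions supported on the nilpotent cone of a $p$-adic Lie algebra.

On the mirror side, the equivariant parameters $y\in\mathfrak t^*$ have cohomological degree $2$. We write $\mathrm{QCoh}^{\rm sh}$ for the derived category of quasi-coherent sheaves with this *sheared* grading. A hat denotes the full subcategory of objects that are complete along $\{y=0\}$; it contains all perfect complexes. Precise definitions are in Sections 4.3 and 5.1.

**Theorem 1.1.** *Let $G=GL_n$, $N=\mathfrak g$ and $X=\mathrm{Hilb}^n(\mathbb C^\times\times\mathbb C)$. There is an equivalence of dg categories*
$$\mathcal D_{\rm nil}\simeq\widehat{\mathrm{QCoh}}{}^{\rm sh}(X).$$
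*It extends to a Verdier quotient functor $\mathcal D^{\rm bd}\to\widehat{\mathrm{QCoh}}{}^{\rm sh}(X)$ with the following properties.*

1. *Multiplication by $t$ corresponds to tensoring with $\mathcal O_X(1)$.*
2. *The sheaf induced from $t^k\mathfrak g(\mathcal O)$ goes to $\mathcal O_X(k)$, and the affine Springer sheaf goes to the Procesi bundle.*
3. *For regular semisimple $\gamma$, the sheaf $\delta_\gamma$ of its conjugacy class goes to a complex whose total cohomology sheaf is $\mathcal F_\gamma$.*

A functor with properties (1) and (3) exists for every $G$ (Proposition 5.1). The category $\mathcal D_{\rm nil}$ itself is described in general by orbifolds.

A *cuspidal datum* $c=(\sigma,C)$ is a facet $\sigma$ of the apartment together with a cuspidal sheaf $C$ on the nilpotent cone of the corresponding Levi subgroup $L_\sigma\subset G(\mathcal K)$. Let $\mathfrak z_\sigma$ be the center of $\mathrm{Lie}\,L_\sigma$, and let $W_c$ be the relative affine Weyl group. Put $H_c=\mathrm{Sym}(\mathfrak z_\sigma^*[-2])\rtimes W_c$. When $\sigma$ is an alcove we call $c$ *principal*, and then $H_c=\mathbb C[T^*T^\vee]\rtimes W$.

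**Theorem 1.2.** *Let $N=\mathfrak g$. For every $G$, the category of complete dg modules $\widehat{\mathrm{Mod}}(\mathbb C[T^*T^\vee]\rtimes W)$ is a direct summand of $\mathcal D_{\rm nil}$. For $GL_n$ it is the whole category. If $G$ is semisimple and simply connected, then*
$$\mathcal D_{\rm nil}\simeq\bigoplus_c\widehat{\mathrm{Mod}}(H_c),$$
*where $c$ runs over the cuspidal data on the faces of a fixed alcove.*

For $G$ simple and simply connected, Li [Li] identifies the category of Betti character sheaves on $G$ with $\bigoplus_c\mathrm{Mod}(\mathrm{Sym}(\mathfrak z_\sigma[1])\rtimes W_c)$. Koszul duality therefore gives the following.

**Corollary 1.3.** *For such $G$ and $N=\mathfrak g$, the category $\mathcal D_{\rm nil}$ is equivalent to the category of Betti character sheaves on the finite-dimensional group $G$.*

These results rest on a theorem that applies beyond the adjoint representation. We say that $N$ satisfies **(JM)** if $\mathcal N$ has finitely many orbits and each $e\in\mathcal N$ admits a cocharacter $\lambda$ of $G$ and an integer $m>0$ with
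$$e\in N^{\lambda=m},\qquad N^{\lambda>0}\subset\mathfrak g\cdot e,\qquad \mathrm{Stab}_G(e)\subset P(\lambda).$$
Here $P(\lambda)$ is the parabolic subgroup with Lie algebra $\mathfrak g^{\lambda\ge0}$. The adjoint representation satisfies (JM) by the theorems of Jacobson–Morozov and Kostant.

Let $\mathcal C_r\subset\mathcal D$ be generated by the sheaves induced from the null cones of the finite-dimensional Moy–Prasad quotients of depth $r$. In Section 3 we define a depth projector $\pi_r$ on $\mathcal D$.

**Theorem 1.4.** *If $N$ satisfies (JM), then for every $r\in\mathbb R$ the functor $\pi_r$ maps $\mathcal D^{>r}$ to $\mathcal C_r$ and restricts to an equivalence $\mathcal D_{\rm nil}\simeq\mathcal C_r$.*

A second application of Theorem 1.4 concerns the ADHM representation.

**Theorem 1.5.** *For $G=GL_n$ and $N=\mathfrak{gl}_n\oplus\mathbb C^n$ there is an equivalence $\mathcal D_{\rm nil}\simeq\widehat{\mathrm{QCoh}}{}^{\rm sh}(\mathrm{Hilb}^n(\mathbb C^2))$. The coordinates $u,v$ on $\mathbb C^2$ have degrees $0,2$, and the completion is along the subschemes supported on $\{uv=0\}$.*

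### 1.2. 3d mirror symmetry

Mirror symmetry predicts that sheaves on $N(\mathcal K)/G(\mathcal K)$, the line operators of the A-twist, correspond to coherent sheaves on the Higgs branch of the mirror theory [DGGH], [GKO, §1.2]. Some support condition or quotient is unavoidable. Already for $G=GL_1$ and $N=\mathfrak g$, the category $\mathcal D$ contains a copy of $\mathcal D_{\rm nil}$ at every point of $\mathcal K$. Theorem 1.1 gives an equivalence in both forms.

We work with $\ell$-adic sheaves rather than $D$-modules, and we do not treat monoidal or factorization structures. Outside $GL_n$ we do not claim that the functor to the partial resolution of [GKO] is an equivalence.

### 1.3. Relation to earlier work

Hilburn and Raskin [HR] proved a de Rham mirror equivalence for the loop space of the affine line. Webster [We1] constructed tilting bundles on resolved Coulomb branches from chosen line operators, treating the ambient category of sheaves heuristically. The new point here is that the category $\mathcal D_{\rm nil}$ is defined by a support condition alone, and we prove that known objects account for all of it.

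Theorem 1.2 is a loop version of the generalized Springer correspondence of Lusztig [Lu1], in the derived form of Rider and Russell [RR]. Ngô and Yun [NY] announced a cuspidal decomposition for character sheaves on loop Lie algebras. He, Heleodoro and Zhu [HHZ] proved one for parahorically induced sheaves on loop groups. Our computation of $\mathcal C_0$ in Section 4 is parallel to these works and to [Li]. The principal algebra $H_c$ is familiar from [GKO], and its degree zero part from [BKV].

Theorem 1.4 is modeled on the homogeneity results of Waldspurger [Wa] and DeBacker [DB]. In particular, Proposition 3.1 is a geometric form of DeBacker's descent and recovery. Related depth projectors appear in [BeKV] and [Ya].

### 1.4. Outline

**Outline of the argument.** Nilpotent loops are in general cut out by infinitely many equations, and $\mathcal D_{\rm nil}$ has no evident generators. We show that it is the limit of the categories $\mathcal C_r$, and that all transition functors are equivalences. This allows us to work at depth zero, where Lusztig's theory applies. For $GL_n$, Haiman's theorems then give the following dictionary, up to shifts.

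| Topology | Algebra | Algebraic geometry |
|---|---|---|
| affine Springer sheaf | $H=\mathbb C[T^*T^\vee]\rtimes S_n$ | Procesi bundle $\mathcal P$ |
| sheaf induced from $\mathfrak g(\mathcal O)$ | $\mathbf eH$ | $\mathcal O_X$ |
| sheaf induced from $t\mathfrak g(\mathcal O)$ | $\mathbf e_-H$ | $\mathcal O_X(1)$ |

Here $\mathbf e$ and $\mathbf e_-$ are the symmetrizer and the antisymmetrizer.

**Outline of the paper.** Section 2 sets up the sheaf theory. Sections 3, 4, 5 and 6 prove Theorems 1.4, 1.2, 1.1 and 1.5, in that order.

## 2. Sheaves on loop spaces

### 2.1. Definitions

We use the ind-constructible sheaves of [BKV, §5]. This theory assigns a cocomplete dg category $\mathcal D(\mathcal X)$ to every prestack and a continuous functor $f^!$ to every morphism. If $f$ is ind-fp-proper, then $f^!$ has a left adjoint $f_!$ satisfying base change [BKV, Proposition 5.3.7].

We write $\mathcal D_P(U)=\mathcal D(U/P)$ and name equivariant objects by their $!$-pullbacks to $U$. We put $\langle m\rangle=[2m](m)$. "Generated" means generated under colimits and shifts, unless we speak of thick subcategories.

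For a lattice $\Lambda\subset N(\mathcal K)$, let $d(\Lambda)$ be its dimension relative to $N(\mathcal O)$. For lattices $\Lambda'\subset\Lambda$ and the projection $q:\Lambda\to\Lambda/\Lambda'$, put $q^*=q^!\langle-d(\Lambda')\rangle$. This functor has a continuous right adjoint $q_*$. A sheaf $F$ on $N(\mathcal K)$ thus has finite-dimensional *components*
$$F[\Lambda/\Lambda']=q_*(F|^!_\Lambda)\in\mathcal D(\Lambda/\Lambda').$$
For $\Lambda'\subset M'\subset M\subset\Lambda$ they satisfy
$$F[M/M']=p_*i^!\,F[\Lambda/\Lambda'],\qquad M/M'\xleftarrow{p}M/\Lambda'\xrightarrow{i}\Lambda/\Lambda'.\tag{2.1}$$
A sheaf on $N(\mathcal K)$ is the same as such a compatible family. For a sheaf $B$ on a vector space with subspaces $U_2\subset U_1$, we likewise write $B[U_1/U_2]=p_*i^!B$.

Suppose that a parahoric subgroup $P$ preserves $\Lambda'\subset\Lambda$. The map $f:\Lambda/P\to N(\mathcal K)/G(\mathcal K)$ is ind-fp-proper, so we get an adjoint pair
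$$\mathrm{Ind}^P_{\Lambda/\Lambda'}=f_!q^*:\ \mathcal D_P(\Lambda/\Lambda')\rightleftarrows\mathcal D\ :\mathrm{Res}^P_{\Lambda/\Lambda'}=q_*f^!.$$
The sheaf underlying $\mathrm{Res}\,F$ is $F[\Lambda/\Lambda']$. Since $\mathrm{Res}$ is continuous, $\mathrm{Ind}$ preserves compact objects.

The category $\mathcal D_P(\Lambda/\Lambda')$ is that of a quotient stack of finite type. It is generated by compact objects, which are constructible. A constructible object $A$ need not be compact, but $\mathrm{RHom}(A,-)$ commutes with filtered colimits that are uniformly bounded below.

If $Q\subset P$ is parahoric and preserves $M'\subset M$ in (2.1), then passing to left adjoints gives
$$\mathrm{Ind}^Q_{M/M'}=\mathrm{Ind}^P_{\Lambda/\Lambda'}\circ\mathrm{ind},\qquad\mathrm{ind}=\mathrm{Av}_!\,i_*p^*.\tag{2.2}$$
Here $\mathrm{Av}_!$ is averaging along the projective variety $P/Q$.

### 2.2. The Mackey filtration

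From now on, all parahoric subgroups contain $T$.

**Lemma 2.1.** *Let $P$ preserve $\Lambda'\subset\Lambda$ and let $Q$ preserve $M'\subset M$. Then $\mathrm{Res}^Q_{M/M'}\mathrm{Ind}^P_{\Lambda/\Lambda'}B$ is functorially a colimit of objects $F_Y$, indexed by the closed finite unions $Y$ of $Q$-orbits in $G(\mathcal K)/P$. Adding the orbit of $w\in\widetilde W$ contributes the cone*
$$\mathrm{Av}_*\,\iota_*\rho^*\big(({}^wB)[U_1/U_2]\big)\langle m_w\rangle,\qquad m_w=\dim QwP/P+d(w\Lambda'\cap M)-d(\Lambda').$$
*Here $U_1,U_2$ are the images of $w\Lambda\cap M$, $w\Lambda\cap M'$ in $w\Lambda/w\Lambda'$, the maps are*
$$U_1/U_2\xleftarrow{\rho}(w\Lambda\cap M)/(w\Lambda\cap M')\xrightarrow{\iota}M/M',$$
*and $\mathrm{Av}_*$ is right adjoint to forgetting equivariance from $Q$ to $Q\cap{}^wP$.*

*Proof.* By base change, the composite is computed by pulling back to the stack $Q\backslash\{(v,gP):v\in M\cap g\Lambda\}$ and pushing forward. Let $F_Y$ be the contribution of the part over $Y$.

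The part over the orbit of $w$ is $(w\Lambda\cap M)/(Q\cap{}^wP)$. The cone is the $*$-pushforward of the $!$-pullback of $q^*B$ to this part. That pullback is
$$q_1^*({}^wB|^!_{U_1})\langle d(w\Lambda'\cap M)-d(\Lambda')\rangle,\qquad q_1:w\Lambda\cap M\to U_1 .$$
Pushforward along the orbit is $\mathrm{Av}_*\langle\dim QwP/P\rangle$. Finally, $(w\Lambda\cap M)/(w\Lambda'\cap M')$ is the fiber product of $U_1$ and $(w\Lambda\cap M)/(w\Lambda\cap M')$ over $U_1/U_2$. Smooth base change gives the formula. ∎

### 2.3. Line operators and formality

For $\eta=(P,\Lambda)$, put $E_\eta=\mathrm{Ind}^P_{\Lambda/\Lambda}\mathbb C$. Fix an automorphism $\varsigma$ of the ground field on which the $\ell$-adic cyclotomic character takes a value $\kappa$ of infinite order. Our stacks are defined over $\mathbb Q$, so $\varsigma$ acts on $\mathcal D$, linearly over the coefficients, and fixes each $E_\eta$.

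**Lemma 2.2.** *Suppose that $\mathfrak g$ is a summand of $N$. Let $\eta=(Q,M)$ and $\eta'=(P,\Lambda)$.*

(a) *$\mathrm{Ext}^*(E_\eta,E_{\eta'})$ is even, and is free over each of $H^*_Q(\mathrm{pt})$ and $H^*_P(\mathrm{pt})$.*

(b) *It is the equivariant Borel–Moore homology of the space of triples ${}_\eta\mathcal R_{\eta'}$ of [BFN], [GKO, §5.2]. Composition is convolution, and $\varsigma$ acts on $\mathrm{Ext}^{2i}$ by $\kappa^{-i}$.*

*Proof.* (a) The cones in Lemma 2.1 are $\mathrm{Av}_*\mathbb C\langle m_w\rangle$, where
$$m_w=\dim\mathfrak q/(\mathfrak q\cap w\mathfrak p)-\dim M/(M\cap w\Lambda)+d(M)-d(\Lambda).$$
Changing $M$ and $\Lambda$ changes this expression by a bounded amount. Taking $M=\mathfrak q\oplus M_1$ and $\Lambda=\mathfrak p\oplus\Lambda_1$ shows that it is bounded above. So the $F_Y$ are uniformly bounded below, and $H_Q^*$ commutes with their colimit. The orbit of $w$ contributes $H^*_{Q\cap{}^wP}(\mathrm{pt})\langle m_w\rangle$, which is even and free over both rings.

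(b) This is the usual comparison [CG, Theorem 8.6.7]. The fiber product $\mathcal Z$ of $M/Q$ and $\Lambda/P$ over $N(\mathcal K)/G(\mathcal K)$ is $Q\backslash{}_\eta\mathcal R_{\eta'}$. Up to shift, a morphism $E_\eta\to E_{\eta'}$ is a map $\omega_{M/Q}\to\mathrm{pr}_{1!}\omega_{\mathcal Z}$. By the proof of (a), it factors through the part over some $Y$. There it descends to finite type, with $M/Q$ replaced by a smooth stack, so it is an equivariant Borel–Moore class.

To compose two morphisms, one pulls back the second along $\mathrm{pr}_2$, composes with the first, and pushes forward along $\mathrm{pr}_{13}$. These are the restriction with supports and the pushforward that define convolution.

Finally, the homology embeds in $T$-equivariant homology. The latter is spanned by products of Chern classes with the classes of cell closures, which are defined over $\mathbb Q$. This gives the action of $\varsigma$. ∎

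**Lemma 2.3** ([DH]). *Let $\mathcal A$ be a dg algebra with even cohomology, possibly with an additional grading. If an automorphism of $\mathcal A$ acts on $H^{2i}(\mathcal A)$ by $\kappa^{-i}$ for all $i$, then $\mathcal A$ is formal.*

*Proof.* Transfer the structure to a minimal $A_\infty$-model $(m_j)$ with an automorphism $(f_j)$. Conjugation by $f_1$ multiplies a map of degree $k$ by $\kappa^{-k/2}$. Hence the components $f_j$ with $j\ge2$, which have degree $1-j$, can be removed by successive changes of coordinates. Then $m_j$ commutes with $f_1$ and has degree $2-j$, so it vanishes for $j\ne2$. ∎

### 2.4. Moy–Prasad lattices

Assume (JM) from now on. Let $\mathfrak a=X_*(T)\otimes\mathbb R$. For $x\in\mathfrak a$ and $r\in\mathbb R$, put
$$N_{x,r}=\prod_{\chi(x)+j\ge r}N_\chi t^j,\qquad N_{x,r+}=\prod_{\chi(x)+j>r}N_\chi t^j,\qquad V_{x,r}=N_{x,r}/N_{x,r+}.$$
Let $P_x$ be the parahoric subgroup with Lie algebra $\mathfrak g_{x,0}$, and let $L_x\supset T$ be its Levi subgroup. Setting $t=1$ identifies $V_{x,r}$ with an eigenspace of $\theta=\exp(2\pi ix)$ in $N$, and $L_x$ with $Z_G(\theta)^\circ$. Let $\mathcal N_{x,r}=V_{x,r}\cap\mathcal N$. We write $\mathrm{Ind}_{x,r}$ and $\mathrm{Res}_{x,r}$ for the functors attached to $P_x$ and $V_{x,r}$.

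For all $(y,s)$ in a neighborhood of $(x,r)$ we have
$$P_y\subset P_x,\qquad N_{x,r+}\subset N_{y,s+}\subset N_{y,s}\subset N_{x,r}.\tag{2.3}$$

**Lemma 2.4.** (a) *Every $v\in N_{x,r}$ has depth $\ge r$. The inequality is strict exactly when its image $\bar v\in V_{x,r}$ lies in $\mathcal N_{x,r}$.*

(b) *$L_x$ has finitely many orbits on $\mathcal N_{x,r}$. Each has a representative $e$ for which the cocharacter $\lambda$ in (JM) can be taken in $X_*(T)$.*

(c) *For such $e$ and every $u$, the image of $\mathfrak g_{x,u}\cdot e$ in $V_{x,r+u}$ contains $V_{x,r+u}^{\lambda>0}$. The affine space $e+V_{x,r}^{\lambda>m}$ is an orbit of a unipotent subgroup of $L_x$.*

*Proof.* (a) Since $p_i$ is $T$-invariant, $p_i(v)$ equals $p_i(\bar v)t^{r\deg p_i}$ plus higher powers of $t$.

(b) Comparing $\theta$-eigenspaces gives $\mathfrak ge\cap V_{x,r}=\mathfrak l_xe$. So each $L_x$-orbit is open in the intersection of its $G$-orbit with $V_{x,r}$, which proves finiteness.

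For $e=0$ take $\lambda=0$. Otherwise the stabilizer $Z$ of the line $\mathbb Ce$ contains the image of $\lambda$ and lies in $P(\lambda)$. Hence $Z$ is the semidirect product of a unipotent group and the centralizer of $\lambda$ in $Z$. The element $\theta\in Z$ is semisimple, so it commutes with a $Z$-conjugate of $\lambda$. This conjugate lies in $L_x$, and $L_x$ conjugates it into $T$.

(c) The first claim follows by decomposing the inclusion $N^{\lambda>0}\subset\mathfrak ge$ under $\theta$. Decomposing under $\lambda$ as well shows that the orbit $\exp(\mathfrak l_x^{\lambda>0})e$ is open in $e+V_{x,r}^{\lambda>m}$. It is also closed, being an orbit of a unipotent group on an affine variety. ∎

Call a sheaf on $V_{x,r}$ *conic* if it is constructible and equivariant for $L_x\times\mathbb G_m$, where $\mathbb G_m$ acts by a positive power of scaling. Simple equivariant perverse sheaves on $\mathcal N_{x,r}$ are conic. Indeed, for the $m$-th power of scaling, the stabilizer of $e$ is $\mathrm{Stab}_{L_x}(e)\rtimes\mathbb G_m$, so its component group is unchanged. These sheaves generate $\mathcal D_{L_x}(\mathcal N_{x,r})$.

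**Lemma 2.5.** *Let $V=V_{x,r}$ and $B\in\mathcal D_{L_x}(V)$. For $\lambda\in\mathfrak a$ and $a<0$, put $B_{\lambda,a}=B[V^{\lambda\ge a}/V^{\lambda>a}]$.*

(a) *If $B$ is conic and its $*$-restriction to $\mathcal N_{x,r}$ is zero, then every $B_{\lambda,a}$ vanishes.*

(b) *If $B\neq0$ is supported on $\mathcal N_{x,r}$, then some $B_{\lambda,a}$ is nonzero.*

*Proof.* The decomposition of $V$ according to the sign of $\lambda-a$ comes from a cocharacter of $T\times\mathbb G_m$. For conic $B$, hyperbolic localization [Br], [Ri] says that a natural map identifies $B_{\lambda,a}$ with $p_!i^*B$, where
$$V^{\lambda=a}\xleftarrow{p}V^{\lambda\le a}\xrightarrow{i}V.$$
By continuity the same holds for the sheaves in (b). Since $V^{\lambda\le a}\subset\mathcal N_{x,r}$, part (a) follows.

For (b), choose $e,\lambda,m$ as in Lemma 2.4 so that the stalk $B_e$ is nonzero. The stalk of $B_{-\lambda,-m}$ at $e$ is $R\Gamma_c(e+V^{\lambda>m},B)$. By Lemma 2.4(c), this is a shift of $B_e$. ∎

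## 3. Homogeneity

Let $\mathcal D_r\subset\mathcal D$ be generated by the images of the functors $\mathrm{Ind}^{P_x}_{N_{x,s}/N_{x,r+}}$, for $x\in\mathfrak a$ and $s\le r$. It is generated by compact objects of $\mathcal D$, so its inclusion has a continuous right adjoint $\pi_r$. By adjunction,
$$\pi_rF=0\iff F[N_{x,s}/N_{x,r+}]=0\ \text{ for all $x$ and all $s\le r$}.$$
For $s\le r$ we have $\mathcal D_s\subset\mathcal D_r$, and hence $\pi_s\pi_r=\pi_s$.

Let $\mathcal C_r$ be generated by the objects $\mathrm{Ind}_{x,r}A$ with $x\in\mathfrak a$ and $A$ supported on $\mathcal N_{x,r}$. By Lemma 2.4(a) and base change, $\mathcal C_r\subset\mathcal D_r\cap\mathcal D^{>r}$.

### 3.1. Descent

**Proposition 3.1.** *If $F\in\mathcal D^{>r}$ and $\mathrm{Res}_{x,r}F=0$ for all $x$, then $\pi_rF=0$.*

*Proof.* Consider the set
$$\Sigma=\{(x,s): s\le r,\ F[N_{x,s}/N_{x,r+}]\ne0\}.$$
It is closed by (2.1) and (2.3). It is invariant under translation by $X_*(T)$, because $F$ is equivariant. Suppose it is nonempty. Since $\mathfrak a/X_*(T)$ is compact, we can choose $(x,s)\in\Sigma$ with $s$ maximal. By hypothesis $s<r$.

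By Lemma 2.4(a), the sheaf $F[N_{x,s}/N_{x,r+}]$ is supported over $\mathcal N_{x,s}$. It is equivariant and there are finitely many orbits. So for some $e\in\mathcal N_{x,s}$ as in Lemma 2.4(b), its $!$-restriction $B$ to the fiber $(e+N_{x,s+})/N_{x,r+}$ is nonzero.

For $\xi\in\mathfrak g_{x,r-s}$, the element $\exp\xi$ acts on this fiber as translation by $\xi e$. By Lemma 2.4(c), these translations include $V_{x,r}^{\lambda>0}$. Equivariance gives $B=p^*p_*B$, where $p$ is the quotient by $V_{x,r}^{\lambda>0}$. Thus $p_*B\ne0$.

Put $y=x+\epsilon\lambda$ for a small $\epsilon>0$. Then
$$N_{y,r+}/N_{x,r+}=V_{x,r}^{\lambda>0},\qquad e+N_{x,s+}\subset N_{y,s+m\epsilon}.$$
By (2.1) and base change, $p_*B$ is a $!$-restriction of $F[N_{y,s+m\epsilon}/N_{y,r+}]$. Hence $(y,s+m\epsilon)\in\Sigma$, contradicting maximality. ∎

**Corollary 3.2.** *We have $\pi_r(\mathcal D^{>r})\subset\mathcal C_r$. In particular, $\mathcal C_r=\mathcal D_r\cap\mathcal D^{>r}$.*

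*Proof.* Given $F\in\mathcal D^{>r}$, choose a triangle $F'\to F\to F''$ with $F'\in\mathcal C_r$ and $F''$ right orthogonal to $\mathcal C_r$. Then $F''\in\mathcal D^{>r}$. So $\mathrm{Res}_{x,r}F''$ is supported on $\mathcal N_{x,r}$ and is right orthogonal to every sheaf supported there. It therefore vanishes. Proposition 3.1 gives $\pi_rF=F'$. ∎

### 3.2. Changing the depth

**Lemma 3.3.** *If $F\in\mathcal D^{>r}$ and $\pi_sF=0$ for some $s<r$, then $\pi_rF=0$.*

*Proof.* The set $\{(x,u):u\le r,\ \mathrm{Res}_{x,u}F\ne0\}$ is closed, is invariant under $X_*(T)$, and lies in the region $u>s$. If $\pi_rF\ne0$, it is nonempty by Proposition 3.1. Choose a point $(x,u)$ in it with $u$ minimal.

The sheaf $B=\mathrm{Res}_{x,u}F$ is supported on $\mathcal N_{x,u}$. Lemma 2.5(b) gives $\lambda$ and $a<0$ with $B_{\lambda,a}\neq0$. For small $\epsilon>0$, formula (2.1) identifies $B_{\lambda,a}$ with $\mathrm{Res}_{x+\epsilon\lambda,\,u+\epsilon a}F$. This contradicts minimality. ∎

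**Lemma 3.4.** *Let $B$ be a conic sheaf on $V_{x,r}$ whose $*$-restriction to $\mathcal N_{x,r}$ is zero. Then $\pi_s\mathrm{Ind}_{x,r}B=0$ for all $s<r$.*

*Proof.* Apply Lemma 2.1 to $\mathrm{Res}_{y,s}\mathrm{Ind}_{x,r}B$. The cone indexed by $w$ is obtained from $B_{\lambda,a}$ with $\lambda=w^{-1}y-x$ and $a=s-r$. It vanishes by Lemma 2.5(a). Since $\mathrm{Ind}_{x,r}B\in\mathcal D^{>s}$, Proposition 3.1 applies. ∎

**Proposition 3.5.** *For all $s\le r$, the functor $\pi_s:\mathcal C_r\to\mathcal C_s$ is an equivalence.*

*Proof.* By transitivity and the connectedness of $\mathbb R$, it suffices to fix $r$ and compare $\mathcal C_r$ with $\mathcal C_s$ for all $s$ close to $r$, on either side.

By compactness of $\mathfrak a/X_*(T)$, if $s$ is close to $r$ then every $y$ admits an $x$ satisfying (2.3). The category $\mathcal C_s$ is generated by the objects $E=\mathrm{Ind}_{y,s}A$ with $A$ simple perverse on $\mathcal N_{y,s}$. By (2.2), each has the form $E=\mathrm{Ind}_{x,r}A'$ with $A'$ conic. In particular, $\mathcal C_s\subset\mathcal D_r$.

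Suppose first that $s>r$. The finite depths form a discrete set, so we may assume $\mathcal D^{>s}=\mathcal D^{>r}$. Corollary 3.2 then gives $\mathcal C_s=\mathcal C_r$, and $\pi_r$ is the identity on this category.

Now let $s<r$. Write $i$ and $j$ for the inclusions of $\mathcal N_{x,r}$ and its complement into $V_{x,r}$. For each generator $E$ we have a triangle
$$\mathrm{Ind}_{x,r}(j_!j^*A')\longrightarrow E\longrightarrow\widetilde E:=\mathrm{Ind}_{x,r}(i_*i^*A'),\qquad\widetilde E\in\mathcal C_r .$$
By Lemma 3.4, $\pi_s$ kills the first term, so $\pi_s\widetilde E=E$. The first term also has no maps to any $F\in\mathcal C_r$, because $\mathrm{Res}_{x,r}F$ is supported on $\mathcal N_{x,r}$. Therefore $\pi_s$ induces an isomorphism
$$\mathrm{RHom}(\widetilde E,F)=\mathrm{RHom}(E,F)=\mathrm{RHom}(\pi_s\widetilde E,\pi_sF).\tag{3.1}$$

If $F\in\mathcal C_r$ is right orthogonal to all $\widetilde E$, then $\pi_sF=0$, and so $F=0$ by Lemma 3.3. Thus the objects $\widetilde E$ generate $\mathcal C_r$. Since $\pi_s$ is continuous, (3.1) shows that it is fully faithful. Its image contains the generators of $\mathcal C_s$, so it is an equivalence. ∎

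### 3.3. Proof of Theorem 1.4

The first assertion is Corollary 3.2. The categories $\mathcal D_r$ together generate $\mathcal D$. Hence $\mathcal D=\lim_r\mathcal D_r$ along the functors $\pi_r$, and $F=\operatorname{colim}_r\pi_rF$ for every $F$.

If $F\in\mathcal D_{\rm nil}$, then $\pi_rF\in\mathcal C_r$ for all $r$. Conversely, if $\pi_rF\in\mathcal C_r$ for all $r$, then $F=\operatorname{colim}_{r\ge s}\pi_rF$ lies in $\mathcal D^{>s}$ for every $s$. So $\mathcal D_{\rm nil}=\lim_r\mathcal C_r$, and Proposition 3.5 finishes the proof. ∎

For $F\in\mathcal D^{>r}$, define
$$\mathrm{Germ}(F)=(\pi_r|_{\mathcal D_{\rm nil}})^{-1}\pi_rF.$$
This does not depend on $r$, so it gives a retraction $\mathrm{Germ}:\mathcal D^{\rm bd}\to\mathcal D_{\rm nil}$, analogous to the Shalika germ expansion. By adjunction,
$$\mathrm{RHom}(E,F)=\mathrm{RHom}(\mathrm{Germ}\,E,\mathrm{Germ}\,F)\qquad\text{for }E\in\mathcal C_r,\ F\in\mathcal D^{>r}.\tag{3.2}$$
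On each $\mathcal D^{>r}$ the functor $\mathrm{Germ}$ has a fully faithful left adjoint. It is therefore a Verdier quotient there, and hence on the union $\mathcal D^{\rm bd}$.

Let $\mathsf t$ be the autoequivalence of $\mathcal D$ given by multiplication by $t$, normalized by $(\mathsf tF)[t\Lambda/t\Lambda']=F[\Lambda/\Lambda']$. It carries $\mathcal D^{>r}$ and $\mathcal D_r$ to $\mathcal D^{>r+1}$ and $\mathcal D_{r+1}$, so it commutes with $\mathrm{Germ}$.

## 4. The generalized Springer correspondence

In this section $N=\mathfrak g$, and we compute $\mathcal C_0$.

### 4.1. Cuspidal data

We recall the finite-dimensional theory [Lu1], [Lu2]; see [RR, §§1–2] for a summary. Let $L$ be a connected reductive group, and let $\mathfrak z_L$ be the center of its Lie algebra.

* **(L1)** Equivariant perverse sheaves on the nilpotent cone form a semisimple category. Parabolic induction and restriction are exact. Every simple object is a summand of one induced from a *cuspidal* sheaf, that is, a simple object killed by all proper restrictions. Among products of general linear groups, only tori carry cuspidal sheaves.
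* **(L2)** A cuspidal sheaf $C$ is extended by zero from an orbit whose connected stabilizer is $Z(L)^\circ$ times a unipotent group. It is orthogonal to all other simple objects, and $\mathrm{Ext}^*(C,C)=\mathrm{Sym}(\mathfrak z_L^*[-2])$.
* **(L3)** Let $C$ be cuspidal for a Levi subgroup $L'\subset L$. Then $N_L(L')/L'$ fixes $C$ and is a reflection group, acting simply transitively on the parabolics with Levi $L'$. Moreover, $\mathrm{Ext}^*(\mathrm{ind}\,C,\mathrm{ind}\,C)=\mathrm{Sym}(\mathfrak z_{L'}^*[-2])\rtimes N_L(L')/L'$, compatibly with induction in stages.

At depth zero, $V_{x,0}=\mathfrak l_x$ and everything depends only on the facet $\sigma$ of $x$. We write $P_\sigma$, $L_\sigma$, $\mathrm{Ind}_\sigma$ and $\mathrm{Res}_\sigma$. Let $\mathfrak a_\sigma$ be the affine span of $\sigma$, and let $W_\sigma$ be the Weyl group of $L_\sigma$. For a cuspidal datum $c=(\sigma,C)$, put
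$$S_c=\mathrm{Ind}_\sigma C,\qquad R_c=\mathrm{Sym}(\mathfrak z_\sigma^*[-2]),\qquad W_c=\mathrm{Stab}_{\widetilde W}(\mathfrak a_\sigma,C)/W_\sigma .$$
By (L1) and (2.2), the $S_c$ generate $\mathcal C_0$. It suffices to take $\sigma$ among the faces of one alcove.

**Lemma 4.1.** (a) *$\mathrm{Ext}^*(S_c,S_{c'})=0$ unless some $w\in\widetilde W$ carries $(\mathfrak a_{\sigma'},C')$ to $(\mathfrak a_\sigma,C)$.*

(b) *$\mathrm{Ext}^*(S_c,S_c)=\mathrm{End}(S_c)\otimes R_c$ as a right $R_c$-module. The Mackey filtration on $\mathrm{End}(S_c)$ has a one-dimensional piece for each element of $W_c$, and no other pieces.*

*Proof.* Apply Lemma 2.1 to $\mathrm{Res}_\sigma S_{c'}$. Take $y\in\sigma$ and $x\in w\sigma'$. Counting affine roots $\psi$ and using the symmetry $\psi\mapsto-\psi$, we get
$$m_w=\#\{\psi(y)\ge0>\psi(x)\}-\#\{\psi(x)>0>\psi(y)\}=\#\{\psi(y)=0>\psi(x)\}.$$
This is the dimension of the relevant partial flag variety of $L_\sigma$. So the cone indexed by $w$ is exactly $\mathrm{ind}\circ\mathrm{res}({}^wC')$, formed through the Levi subgroup $L_\sigma\cap{}^wL_{\sigma'}$.

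These cones are perverse. Hence the $F_Y$ are perverse, the maps between them are split injections, and $\mathrm{Ext}^*(C,-)$ commutes with their colimit. By cuspidality, a cone contains $C$ only if ${}^w(L_{\sigma'},C')=(L_\sigma,C)$, and then it equals $C$. Now apply (L2). ∎

### 4.2. The Ext algebras

**Proposition 4.2.** *Suppose that $c$ is principal, or that $G$ is semisimple and simply connected. Then $\mathrm{REnd}(S_c)$ is quasi-isomorphic to $H_c=R_c\rtimes W_c$ with zero differential.*

*Proof.* By (L3), $W_c$ contains the reflection in every facet of codimension one in $\mathfrak a_\sigma$. These reflections generate a Coxeter group $W_c^\circ$, which acts simply transitively on the open facets of $\mathfrak a_\sigma$. Its simple reflections come from the walls of $\sigma$, and its braid relations from the faces of codimension two.

In the simply connected case $W_c=W_c^\circ$, since the stabilizer of $\sigma$ in $\widetilde W$ is $W_\sigma$. In the principal case $W_c=W_c^\circ\rtimes\Omega$, where $\Omega=N_{G(\mathcal K)}(P_\sigma)/P_\sigma$ acts on $S_c$ by transport of structure.

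For each face $\tau$ of $\sigma$ we have $S_c=\mathrm{Ind}_\tau(\mathrm{ind}\,C)$. Applying (L3) to the faces of codimension one and two gives a homomorphism
$$\phi:H_c\to\mathrm{Ext}^*(S_c,S_c).$$

Say that $a\in\mathrm{End}(S_c)$ has *leading term* $v\in W_c$ if it comes from the closure of the $P_\sigma$-orbit of $v$ and is nonzero in the piece indexed by $v$. We claim that $\phi(v^{-1})$ has leading term $v$. This is clear for $v$ of length zero.

Suppose that $a$ has leading term $v$. Let $s$ be the reflection in a wall $\tau$ of $\sigma$ that does not separate $\sigma$ from $v\sigma$. Write
$$\mathrm{End}(S_c)=\mathrm{Hom}(\mathrm{ind}\,C,\mathrm{Res}_\tau S_c).$$
Precomposition with $\phi(s)$ preserves the coarser filtration by $P_\tau$-orbits. By the assumption on $s$, the groups $P_\tau\cap{}^vP_\sigma$ and $P_\sigma$ have the same image in $L_\tau$. So the $P_\tau$-orbit of $v$ contributes $\mathrm{End}(\mathrm{ind}\,C)=\mathbb C1\oplus\mathbb Cs$.

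Inside this orbit, the $P_\sigma$-orbit of $v$ is closed and contributes the line $\mathbb C1$. That of $sv$ is open and contributes the quotient. Hence $a\circ\phi(s)$ has leading term $sv$, and the claim follows by induction on length. By Lemma 4.1(b), $\phi$ is an isomorphism.

It remains to prove formality. There are finitely many cuspidal sheaves, so after replacing $\varsigma$ by a power we may assume that it fixes $C$. It acts on the degree $2i$ part of $R_c$ by $\kappa^{-i}$, and it fixes $\phi(\Omega)$. For a wall $\tau$, the only involutions in $\mathrm{End}(\mathrm{ind}\,C)$ that induce the reflection on $R_c$ are $\pm s$. So $\varsigma^2$ fixes each $\phi(s)$, and Lemma 2.3 applies to $\varsigma^2$. ∎

### 4.3. Proof of Theorem 1.2

A dg module over $H_c$ is *torsion* if $\mathfrak z_\sigma^*$ acts locally nilpotently on its cohomology. It is *complete* if it lies in the double right orthogonal of the torsion modules. We write $\widehat{\mathrm{Mod}}(H_c)$ for the category of complete modules. It is equivalent to the category of torsion modules.

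Form the Koszul complex of $C$ on a basis of $\mathfrak z_\sigma^*$. By (L2) and the description of sheaves on the classifying stack of a torus, it is compact and generates the same subcategory as $C$. Its induction $K_c$ is therefore a compact generator of the subcategory $\mathcal C_c$ generated by $S_c$.

**Lemma 4.3.** *Under the hypotheses of Proposition 4.2, $\mathrm{RHom}(S_c,-)$ is an equivalence $\mathcal C_c\simeq\widehat{\mathrm{Mod}}(H_c)$. It identifies the thick subcategory generated by $S_c$ with the perfect modules.*

*Proof.* Let $\Theta:\mathrm{Mod}(H_c)\to\mathcal C_c$ be the left adjoint. It is fully faithful on perfect modules, and $K_c=\Theta K$ for a perfect module $K$. Since $K_c$ is compact, $\mathrm{RHom}(K,M)=\mathrm{RHom}(K_c,\Theta M)$ for all $M$. So $\Theta$ is an equivalence on the subcategory generated by $K$, and its kernel is the right orthogonal of $K$.

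The subcategory generated by $K$ consists of the torsion modules, because $K$ is torsion and a nonzero torsion module has nonzero Koszul cohomology. Hence the right adjoint of $\Theta$ is fully faithful, with image the complete modules. ∎

By Lemma 4.1(a) and the compactness of the $K_c$, the principal subcategory is a direct summand of $\mathcal C_0$. For $GL_n$ there are no other cuspidal data, by (L1).

Now let $G$ be semisimple and simply connected, and let $c,c'$ lie on faces of one alcove. Suppose that $w$ is as in Lemma 4.1(a). After changing $w$ by an element of $W_c$, we have $w\sigma'=\sigma$. This forces $\sigma=\sigma'$ and $w\in W_\sigma$, so $c=c'$. Hence $\mathcal C_0=\bigoplus_c\mathcal C_c$. Theorem 1.4 and Lemma 4.3 finish the proof. ∎

**Example 4.4.** For $SL_2$, each vertex of the alcove carries one cuspidal sheaf. Thus
$$\mathcal D_{\rm nil}\simeq\widehat{\mathrm{Mod}}(\mathbb C[x^{\pm1},y]\rtimes S_2)\oplus\mathrm{Vect}\oplus\mathrm{Vect}.$$

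## 5. The mirror functor

### 5.1. Construction

We keep $N=\mathfrak g$. Let $E_k=E_\eta$ for $\eta=(G(\mathcal O),t^k\mathfrak g(\mathcal O))$. It is induced from the origin of $V_{0,k-1}$, so it lies in $\mathcal C_{k-1}$. Put $\mathcal E_k=\mathrm{Germ}(E_k)$, so that $\mathsf t\mathcal E_k=\mathcal E_{k+1}$.

Using $\mathsf t$, composition makes $\bigoplus_{k\ge0}\mathrm{RHom}(\mathcal E_{-k},\mathcal E_0)$ a graded dg algebra. By (3.2), its cohomology is
$$\mathbf A=\bigoplus_{k\ge0}\mathbf A_k,\qquad\mathbf A_k=\mathrm{Ext}^*(E_{-k},E_0).$$
By Lemma 2.2, this is the graded Coulomb branch algebra of [GKO], and $X=\operatorname{Proj}\mathbf A$ is their partial resolution. By Lemma 2.3, the dg algebra is quasi-isomorphic to $\mathbf A$.

Define $\mathrm{QCoh}^{\rm sh}(X)$ as the derived category of graded dg $\mathbf A$-modules, modulo those with $\mathbf A_{>0}$-torsion cohomology. The total cohomology of an object $M$ is a $\mathbb G_m$-equivariant quasi-coherent sheaf $\mathcal H(M)$ on $X$. We call $M$ *torsion* if $\mathcal H(M)$ is supported over $\{y=0\}\subset T^*T^\vee/W$, and we define complete objects as in Section 4.3. The mirror functor is
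$$\Psi:\mathcal D_{\rm nil}\to\mathrm{QCoh}^{\rm sh}(X),\qquad\Psi(F)=\bigoplus_{k}\mathrm{RHom}(\mathcal E_{-k},F).\tag{5.1}$$

For $\gamma\in\mathfrak g(\mathcal K)$, consider the sheaf on $\mathfrak g(\mathcal K)$ whose component on $\Lambda/\Lambda'$, for $\Lambda\ni\gamma$, is the skyscraper at $\gamma+\Lambda'$. Let $\delta_\gamma\in\mathcal D$ be obtained from it by $*$-averaging over $G(\mathcal O)$, followed by $!$-pushforward to $\mathfrak g(\mathcal K)/G(\mathcal K)$. It lies in $\mathcal D^{>r}$ whenever $r$ is less than the depth of $\gamma$.

**Proposition 5.1.** *For every $G$ we have $\Psi(\mathsf tF)=\Psi(F)(1)$ and $\Psi(\mathcal E_k)=\mathcal O_X(k)$. If $\gamma$ is regular semisimple, then $\mathcal H(\Psi\,\mathrm{Germ}\,\delta_\gamma)=\mathcal F_\gamma$.*

*Proof.* The first two claims follow from (5.1). For the last, (3.2) gives
$$\mathrm{Ext}^*(\mathcal E_{-k},\mathrm{Germ}\,\delta_\gamma)=\mathrm{Ext}^*(E_{-k},\delta_\gamma)\qquad\text{for }k\gg0 .$$
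Put $M=t^{-k}\mathfrak g(\mathcal O)$. By base change, $\mathrm{Res}^{G(\mathcal O)}_{M/M}\delta_\gamma$ is a colimit over finite unions $Y$ of Schubert varieties. Its terms are the direct images in $\mathcal D(BG)$ of the dualizing complexes of $\mathrm{Sp}_{t^k\gamma}\cap Y$. They are uniformly bounded below, since $\mathrm{Sp}_{t^k\gamma}$ has finite dimension [KL]. Hence
$$\mathrm{Ext}^*(E_{-k},\delta_\gamma)=\operatorname{colim}_YH_{-*}(\mathrm{Sp}_{t^k\gamma}\cap Y)=H_{-*}(\mathrm{Sp}_{t^k\gamma}).$$
The description of composition in Lemma 2.2(b) shows that $\mathbf A$ acts by the convolution of [GKO, §7.2]. This graded module defines $\mathcal F_\gamma$. ∎

### 5.2. Proof of Theorem 1.1

Let $G=GL_n$. Put $R=\mathbb C[y_1,\dots,y_n]$, $\mathbb B=R[x_1^{\pm1},\dots,x_n^{\pm1}]$ and $H=\mathbb B\rtimes S_n$. Let $A\subset\mathbb B$ be the space of antisymmetric elements, and let $J=\mathbb BA$. We use the following known results.

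* **(G)** $\mathbf A$ is a commutative domain generated by $\mathbf A_0$ and $\mathbf A_1$ [GKO, Theorem 3.6].
* **(H1)** $\operatorname{Proj}\bigoplus A^k=\mathrm{Hilb}^n(\mathbb C^\times\times\mathbb C)$. The module $\bigoplus J^k$ defines a vector bundle $\mathcal P$, the Procesi bundle, and each $J^k$ is flat over $R$ [Ha1].
* **(H2)** $\mathcal P$ is a tilting generator, and the natural map $H\to\mathrm{End}(\mathcal P)$ is an isomorphism [BKR], [Ha2].

The last two follow from the case of $\mathbb C^2$ by inverting $x_1\cdots x_n$.

We also need an elementary observation. The algebra $R\rtimes S_n$ is finite over $R^{S_n}$, and its simple modules are induced from irreducible representations of stabilizers of points. Consequently:

* **(E)** The two-sided ideal $(\mathbf e)$ contains a nonzero homogeneous element $f\in R^{S_n}$. The two-sided ideal $(\mathbf e,\mathbf e_-)$ contains two coprime elements of $R^{S_n}$.

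For the second statement, note that outside codimension two all stabilizers have order at most two.

*Step 1: the coordinate ring.* Let $S$ be the affine Springer sheaf, that is, $S_c$ for the principal datum, and put $\mathcal S=\mathrm{Germ}(S)$. Then $\mathrm{REnd}(\mathcal S)\simeq H$.

By (2.2), $S$ is $\mathrm{Ind}_{0,0}$ of the Springer sheaf on $\mathcal N$. After twisting by the sign character if necessary, $\mathbf e$ and $\mathbf e_-$ cut out the summands $\mathbb C_{\mathcal N}[\dim\mathcal N]$ and $\mathbb C_0$ of the latter. The second induces to $E_1$. By Lemma 3.4, the map $E_0=\mathrm{Ind}_{0,0}\mathbb C_{\mathfrak g}\to\mathrm{Ind}_{0,0}\mathbb C_{\mathcal N}$ becomes an isomorphism under $\mathrm{Germ}$. Suppressing even shifts, we get
$$\mathcal E_0=\mathbf e\mathcal S,\qquad\mathcal E_1=\mathbf e_-\mathcal S.$$

Thus $\mathbf A_0=\mathbf eH\mathbf e=\mathbb B^{S_n}$ and $\mathbf A_1=\mathbf e_-H\mathbf e=A$. The module $A$ has rank one, so by (G) the algebra $\mathbf A$ is the symmetric algebra of $A$ modulo torsion. That is, $\mathbf A=\bigoplus A^k$.

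*Step 2: the Procesi bundle.* For $k\ge0$, let $M_k=\mathrm{Ext}^*(\mathcal E_{-k},\mathcal S)$. It is free over $R$ by (3.2) and Lemma 2.2(a), and $M_0=H\mathbf e=\mathbb B$. Composition gives an $H$-linear map
$$\mu_k:\mathbb B\otimes_{\mathbf A_0}\mathbf A_k\to M_k.$$
On $\mathbf e$-parts it is the identity of $\mathbf A_k$. By (E), its kernel is exactly the $R$-torsion. The same holds for the multiplication map onto $J^k\otimes\mathrm{sgn}^k$. So the image of $\mu_k$ is $J^k\otimes\mathrm{sgn}^k$.

On $\mathbf e_-$-parts, $\mu_k$ is the product $\mathbf A_1\otimes\mathbf A_k\to\mathbf A_{k+1}$, which is surjective by (G). By (E), $M_k/J^k$ is killed by two coprime elements $g,h\in R$.

These elements form a regular sequence on the flat module $J^k$. For $m\in M_k$, the relation $h(gm)=g(hm)$ in $J^k$ therefore gives $gm\in gJ^k$, and so $m\in J^k$. Hence $\bigoplus M_k=\bigoplus J^k$. This shows that $\mathcal H(\Psi\mathcal S)=\mathcal P$, with its natural action of $H$.

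*Step 3: perfect complexes.* For an object $M$, a finite invariant affine cover of $X$ gives a spectral sequence from $H^*(X,\mathcal P^\vee\otimes\mathcal H(M))$ to $\mathrm{Ext}^*(\mathcal P,M)$. For $M=\Psi\mathcal S$ only $H^0$ occurs, by (H2). So the identity of $\mathcal P$ lifts to an isomorphism $\mathcal P\simeq\Psi\mathcal S$, and $\Psi$ induces an isomorphism
$$H=\mathrm{Ext}^*(\mathcal S,\mathcal S)\xrightarrow{\ \sim\ }\mathrm{Ext}^*(\Psi\mathcal S,\Psi\mathcal S).$$
Let $\mathcal T$ be the thick subcategory generated by $\mathcal S$. Since $\mathcal P$ is a generator, $\Psi$ identifies $\mathcal T$ with the category of perfect objects in $\mathrm{QCoh}^{\rm sh}(X)$.

*Step 4: every $\mathcal E_k$ lies in $\mathcal T$.* First let $k\ge1$, and put $M'=\mathrm{Ext}^*(\mathcal S,\mathcal E_k)$. It is free over $R$ by (3.2) and Lemma 2.2(a). Also $M'\mathbf e=\mathbf A_k$ is finitely generated over $\mathbf A_0$. By (E),
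$$M'\cong M'f\subset M'\mathbf eH.$$
The algebra $H$ is Noetherian of finite global dimension. So $M'$ is finitely generated and $\mathrm{RHom}(\mathcal S,\mathcal E_k)$ is perfect. Lemma 4.3 gives $\mathcal E_k\in\mathcal T$.

For any $k_0$, the line bundles $\mathcal O_X(k)$ with $k\ge k_0$ generate the perfect objects as a thick subcategory. Taking $k_0=1$ and $k_0=2$ and using Step 3, we get $\mathsf t\mathcal T=\mathcal T$. Hence $\mathcal E_k\in\mathcal T$ for all $k\in\mathbb Z$.

*Step 5: conclusion.* By Step 4 and (5.1), $\Psi$ factors as $\mathrm{RHom}(\mathcal S,-)$ followed by a continuous functor $\mathrm{Mod}(H)\to\mathrm{QCoh}^{\rm sh}(X)$. By Step 3 the latter is an equivalence on compact objects, hence an equivalence.

On both sides, the torsion objects are those that vanish after inverting any homogeneous element of $R^{S_n}$ of positive degree. So the equivalence matches torsion objects, and therefore complete objects. By Theorem 1.4 and Lemma 4.3, $\Psi$ is an equivalence onto $\widehat{\mathrm{QCoh}}{}^{\rm sh}(X)$.

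The required extension to $\mathcal D^{\rm bd}$ is $\Psi\circ\mathrm{Germ}$. Its properties follow from Section 3.3, Proposition 5.1 and Step 3. ∎

## 6. The ADHM representation

In this section we prove Theorem 1.5. Let $G=GL_n$ and $N=\mathfrak{gl}_n\oplus\mathbb C^n$. The null cone is the enhanced nilpotent cone, and we use its description by Achar and Henderson [AH, §§2–3].

Its orbits are indexed by bipartitions $(\mu;\nu)$ and have connected stabilizers. A representative $e=(z,v)$ has a basis $v_{ij}$, $1\le j\le\mu_i+\nu_i$, with
$$zv_{ij}=v_{i,j-1},\qquad v=\sum_iv_{i,\mu_i},\qquad v_{i,0}=0.$$
Let $\lambda$ act on $v_{ij}$ with weight $\mu_i-j+1$. Then $e\in N^{\lambda=1}$, and $G\times^{P(\lambda)}N^{\lambda>0}\to\overline{Ge}$ is their resolution of singularities. It is an isomorphism over $Ge$. Hence $\mathrm{Stab}_G(e)\subset P(\lambda)$, and $P(\lambda)e$ is open in $N^{\lambda>0}$. So (JM) holds, and $\mathcal D_{\rm nil}\simeq\mathcal C_0$.

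Write $N^{\lambda>0}=\mathfrak u\oplus U$, where $\mathfrak u$ is the nilradical of $\mathrm{Lie}\,P(\lambda)$. By the decomposition theorem, $\mathrm{IC}(Ge)$ is a shifted summand of the sheaf induced from $\mathbb C_{\mathfrak u\oplus U}$. The skyscraper at zero is a summand of the Springer sheaf of the Levi subgroup. So we may replace $\mathfrak u$ by the nilradical of a Borel subalgebra preserving $U$.

For every $x$, the group $L_x$ is a product of general linear groups. The space $V_{x,0}$ is $\mathfrak l_x$, possibly together with the standard representation of one factor. By the previous paragraph and (2.2), $\mathcal C_0$ is generated by the objects $E_{(I,\mathfrak i^+\oplus\Lambda)}$. Here $I$ is an Iwahori subgroup, $\mathfrak i^+$ is the pronilpotent radical of its Lie algebra $\mathfrak i$, and $\Lambda\subset\mathcal K^n$ is an $I$-stable lattice. All pairs $(I,\Lambda)$ are conjugate, so one such object $S$ generates $\mathcal C_0$.

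For generic $x$ we have $N_{x,0+}=\mathfrak i^+\oplus\Lambda$ and $V_{x,0}=\mathfrak t$. By Lemma 3.4, $S=\mathrm{Ind}_{x,0}\mathbb C_0$ has the same germ as
$$E_{(I,\mathfrak i\oplus\Lambda)}=\mathrm{Ind}_{x,0}\mathbb C_{\mathfrak t},$$
which lies in $\mathcal C_{-\epsilon}$ for small $\epsilon>0$. By (3.2) and Lemmas 2.2 and 2.3, $\mathrm{REnd}(S)$ is formal, and its cohomology is the Iwahori Coulomb branch algebra of $(G,N)$.

By [We2, §4] and [BEF, §4], the quantization of this algebra is the rational Cherednik algebra of $S_n$. Setting the parameters to zero gives
$$\mathrm{REnd}(S)\simeq\mathbb C[u_1,\dots,u_n,v_1,\dots,v_n]\rtimes S_n,\qquad\deg u_i=0,\quad\deg v_i=2,\quad y_i=u_iv_i.$$
The Koszul complex of $S$ on the $y_i$ is a compact generator of $\mathcal C_0$. The proof of Lemma 4.3 identifies $\mathcal C_0$ with the dg modules that are complete along $\{y=0\}$. Finally, the $\mathbb G_m$-equivariant tilting generator $\mathcal P$ on $\mathrm{Hilb}^n(\mathbb C^2)$ [BKR], [Ha2] identifies these modules with $\widehat{\mathrm{QCoh}}{}^{\rm sh}(\mathrm{Hilb}^n(\mathbb C^2))$. ∎
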